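# A cumulant approach to model-free dimension reduction with log-concave predictors

Claude

*Autonomous unpublished manuscript*

**Abstract.** The linearity condition of sufficient dimension reduction is usually defended on the ground that most projections of a high-dimensional vector are nearly normal. We prove a version of this principle for *all* projections. Let the $p$ predictors satisfy a Poincaré inequality, as every standardized log-concave vector does, and let the response be arbitrary. For fixed $q$, we compute a list of projections with $p^{\mathrm{poly}(1/\varepsilon)}$ observations and operations. Every $q$-dimensional projection is then a listed one plus a remainder which, up to an error $\varepsilon$, is normal and independent of both the listed part and the response. At this cost, (1) a composite quantile criterion is minimized globally over all projections, with no model; (2) the central subspace and its dimension are recovered exhaustively, without ellipticity and in the presence of outlying responses; and (3) halfspaces are learned properly to error $\mathrm{opt}+\varepsilon$ under every log-concave law, where the best previous exponent of $p$ was exponential in $\mathrm{poly}(1/\varepsilon)$. The exponent of the list size must grow at least linearly in $1/\varepsilon$.

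## 1. Introduction

Let $Y$ be a scalar response and $X\in\mathbb R^p$ a vector of predictors. Sufficient dimension reduction [Li (1991), Cook (1998)] seeks a $p\times q$ matrix $B_0$ such that
$$
F(y\mid X)=F(y\mid B_0^\top X)\qquad\text{for all }y. \tag{1.1}
$$
The smallest column space for which (1.1) holds is the central subspace $\mathcal S_0$, and its dimension is the structural dimension.

Inverse regression methods are cheap, but they need $E(X\mid B_0^\top X)$ to be linear, often need $\operatorname{Cov}(X\mid B_0^\top X)$ to be constant, and may miss directions. Forward methods avoid these conditions [Xia et al. (2002), Xia (2007), Dalalyan, Juditsky and Spokoiny (2008)]. Among them, the composite quantile approach of Kong and Xia (2014) is exhaustive and is designed to resist outliers. Its theory, however, is for fixed $p$ and asks for more than $3p/2+3$ derivatives. It starts from smoothing in $\mathbb R^p$, and its minimum average variance version is a nonconvex problem. One would like to know whether the aims of that approach can be met at a cost polynomial in $p$, for nonelliptical predictors, and even when (1.1) fails.

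A classical line of work suggests that they might. Most projections of a high-dimensional vector are nearly normal [Diaconis and Freedman (1984), Klartag (2007)], and nearly satisfy the two conditions above [Hall and Li (1993), Steinberger and Leeb (2018)]. But a given regression need not depend on a typical projection. Suppose that $X$ has independent Laplace coordinates and
$$
b=2^{-1/2}e_1+\{2(p-1)\}^{-1/2}(e_2+\cdots+e_p). \tag{1.2}
$$
Then $b^\top X$ is far from normal. It does become nearly normal once the first term is removed, and there are only $p$ places where such a term can sit. This splitting into large and small coordinates is a standard tool for product measures [Servedio (2007)]. For dependent predictors there are no distinguished coordinates to inspect.

The same difficulty is known in learning theory. With normal predictors, a halfspace can be fitted to arbitrary labels, with error within $\varepsilon$ of the best, in time $p^{\mathrm{poly}(1/\varepsilon)}$ [Kalai et al. (2008)], and the fit can itself be a halfspace [Diakonikolas, Kane, Kontonis, Tzamos and Zarifis (2021)]. Such a running time is also available for product measures [Blais, O'Donnell and Wimmer (2010)]. For normal predictors the multi-index problem is well understood too [Damian, Lee and Bruna (2025), Diakonikolas, Iakovidis, Kane and Zarifis (2025)].

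For general log-concave predictors, polynomial regression gives $p^{2^{\mathrm{poly}(1/\varepsilon)}}$ [Kalai et al. (2008), Kane, Klivans and Meka (2013)]. An exponential degree is intrinsic to that method, because polynomial approximation under the Laplace weight converges only logarithmically [Freud, Giroux and Rahman (1978)]. The closest work to ours is Diakonikolas, Kane and Ma (2026). They record this bound as the best known for error $\mathrm{opt}+\varepsilon$, even for one halfspace, and obtain error $(1+c)\,\mathrm{opt}+\varepsilon$ with an exponent that depends on $c$.

We show that the splitting in (1.2) exists under a Poincaré inequality alone. It can be computed from data, and the remainder can also be made independent of the response (Theorem 1). The exponent of $p$ is polynomial in $q/\varepsilon$. As consequences we obtain (1) global minimization of a composite quantile criterion with no model (Theorem 2); (2) exhaustive and robust estimation of $\mathcal S_0$ and its dimension for log-concave predictors (Theorem 3); and (3) proper agnostic learning of halfspaces, and of functions of a fixed number of them, in time $p^{\mathrm{poly}(1/\varepsilon)}$ under every log-concave law (Theorem 4).

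Several ingredients are borrowed. Bounds for Appell tensors under a Poincaré inequality were used by Liu and Li (2022) and by Diakonikolas, Kane and Ma (2026). Random contraction is familiar from tensor decomposition [Ma, Shi and Steurer (2016)]. The Gaussian shift in Lemma 2 comes from the proof of the dual Sudakov inequality [Ledoux and Talagrand (1991)], and the greedy iteration is in the spirit of Frieze and Kannan (1999). Replacing uninfluential directions by noise is the route to proper learning taken in the normal case cited above. The new step is Lemma 2, which turns an exponentially small value of a high-order tensor into a polynomially large correlation.

Section 2 gives two lemmas on tensors, and Section 3 describes the procedure. Section 4 states the decomposition theorem. Sections 5 and 6 apply it to dimension reduction. Section 7 treats a lower bound and halfspaces, and Section 8 concludes. The proofs are in the Appendix.

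## 2. A cumulant approach

Throughout, $p\ge2$, and $c,C$ are positive absolute constants that may change from line to line. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|_s$ for the $L^s$ norm. Suppose that
$$
|EX|\le1,\qquad \operatorname{Var}f(X)\le E|\nabla f(X)|^2\quad\text{for all smooth }f. \tag{2.1}
$$
Then $\Sigma=\operatorname{Cov}(X)\preceq I$, and $\|v^\top X\|_s\le Cs$ for unit $v$ and $s\ge1$ [Gromov and Milman (1983)].

Define the symmetric cumulant tensors $\kappa_r$ and Appell tensors $H_j(x)$ by
$$
\log Ee^{t^\top X}=\sum_{r\ge1}\frac{\kappa_r(t^{\otimes r})}{r!},\qquad
\frac{e^{t^\top x}}{Ee^{t^\top X}}=\sum_{j\ge0}\frac{H_j(x)(t^{\otimes j})}{j!}. \tag{2.2}
$$
For a bounded random variable $\psi$, put $T_j(\psi)=E\{\psi H_j(X)\}$. For $j\ge1$ this is the joint cumulant of $\psi$ and $j$ copies of $X$. Thus the $\kappa_r$ with $r\ge3$ measure nonnormality, and the $T_j(\psi)$ measure dependence between $\psi$ and $X$.

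**Lemma 1.** *Under (2.1):*

(i) $\|T_j(\psi)\|_F\le j!\,\|\psi\|_2$;

(ii) *for $a,b\ge1$ with $a+b=r$, the $p^a\times p^b$ unfolding of $\kappa_r$ has operator norm at most $2^rr!$.*

Now consider a tensor $S$ with $r$ *free* indices of range $p$, together with a row index and a column index of range at most $p$. Assigning each free index to the rows or to the columns gives $2^r$ matrices. Let $\|S\|_*$ be the largest of their operator norms. Write $S(x_1,\dots,x_j)$ for the contraction of the first $j$ free indices with $x_1,\dots,x_j$. Then $\|S(x)\|_*\le|x|\,\|S\|_*$.

The *random contraction* of $S$ is the following procedure. Draw independent $g_1,\dots,g_r\sim N(0,I_p)$, and let $S_0=S$ and $S_j=S(g_1,\dots,g_j)$. For each $j$, find the leading singular vectors of the unfolding that attains $\|S_j\|_*$. Applying them to the same unfolding of $S_{j-1}(x)$ gives a linear form $u_j^\top x$ such that
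$$
u_j^\top g_j=\|S_j\|_*,\qquad u_j^\top x\le\|S_{j-1}(x)\|_*\quad\text{for all }x. \tag{2.3}
$$
The outputs are $v_j=u_j/|u_j|$ for $j=1,\dots,r$, with an arbitrary unit vector when $u_j=0$.

**Lemma 2.** *Let $r\ge1$, $0<\beta\le1$ and $|w_1|,\dots,|w_r|\le1$. Suppose that*
$$
\|S(w_1,\dots,w_r)\|\ge\beta^r\|S\|_*>0 .
$$
*Then, with probability at least $p^{-Cr^2/\beta^2}$, some $j$ satisfies $v_j^\top w_j\ge\beta/2$.*

The hypothesis involves $\beta^r$, while the conclusion involves only $\beta$. This is what allows cumulants of order $\mathrm{poly}(1/\varepsilon)$ to be used without an exponential loss in the exponent of $p$.

## 3. Construction of the candidate directions

Fix $q\ge1$ and $0<\varepsilon<1/2$. Let $\mathcal B$ be the set of $p\times q$ matrices whose columns have length at most one. With $C_0$ a large absolute constant, put
$$
R=\frac{C_0\sqrt q}{\varepsilon},\qquad \rho=qR,\qquad K=2\lceil C_0\rho^2\rceil,\qquad \delta=\frac{\varepsilon}{C_0\rho^5},\qquad \eta=\frac\delta{64},\qquad \zeta=\frac{\delta^K}4 .
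$$
Let $\Omega=\{\omega\in(\pi/2R)\mathbb Z^q:\max_i|\omega_i|\le R\}$, and let $N\le(2R^2)^q$ be its size. Let $\mathcal H$ consist of the real trigonometric polynomials with frequencies in $\Omega$ that are bounded by one.

Consider a matrix $A$ with columns of length at most 2, and a matrix $W=(w_1,\dots,w_q)\in\mathcal B$. Call the pair $(A,W)$ *regular* if, for all choices of $\alpha_1,\alpha_2,\ldots\in\{1,\dots,q\}$,
$$
\|\kappa_r(w_{\alpha_1},\dots,w_{\alpha_{r-2}})\|\le r!\,\delta^{r-2},\qquad 3\le r\le K+2, \tag{3.1}
$$
$$
|T_j(\psi)(w_{\alpha_1},\dots,w_{\alpha_j})|\le j!\,\delta^{j},\qquad 1\le j\le K. \tag{3.2}
$$
Condition (3.2) is required for every $\psi=I\{Y\le y\}h(A^\top X)$ with $y\in(-\infty,\infty]$ and $h\in\mathcal H$.

We want to find, without knowing $B$, a matrix $A$ such that $(A,B-A)$ is regular. A violation of (3.1) or (3.2) lets Lemma 2 guess a vector correlated with a column of $B-A$. Moving $A$ along that vector brings it closer to $B$.

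One *run* starts from $A=0$ and repeats the following steps $T=\lceil q/\eta^2\rceil$ times.

*Step 1.* Toss a fair coin to choose a tensor $S$.

- On heads, draw $r$ uniformly from $\{3,\dots,K+2\}$. Take $S=\kappa_r$, with $r-2$ free indices.
- On tails, draw $j$ uniformly from $\{1,\dots,K\}$, and let $y$ be a newly observed response. Let $h$ be a real trigonometric polynomial with frequencies in $\Omega$ whose $N$ coefficients are independent and uniform on $[-2,2]$. Take $S=T_j(I\{Y\le y\}h(A^\top X))$, with $j$ free indices and with row and column indices of range one.

*Step 2.* Estimate $S$ from $m=\lceil\zeta^{-2}(pK)^{C_0K}\rceil$ new observations, by substituting sample moments in the formula for cumulants.

*Step 3.* Apply the random contraction to the estimate. Choose one of its outputs $v$ and one column of $A$ uniformly at random, and add $\eta v$ to that column.

Make $\lceil C_0\,pq\log(q/\varepsilon)\,\nu^{-T}\rceil$ independent runs, where
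$$
\nu=(\zeta/N)^{C_0N}\,p^{-C_0K^2/\delta^2}.
$$
The list $\mathcal A$ consists of all visited matrices whose columns have length at most 2.

## 4. Assumptions and theoretical results

The observations are independent copies of $(X,Y)$. In this section and the next, (2.1) is the only assumption, and nothing is assumed about $Y$.

Condition (2.1) holds, after rescaling, for every isotropic log-concave vector. Indeed, there is an absolute constant $c_*$ such that
$$
\operatorname{Var}f(X)\le c_*^2\,E|\nabla f(X)|^2\qquad\text{for all isotropic log-concave }X. \tag{4.1}
$$
This is the Kannan–Lovász–Simonovits conjecture, recently proved; see Bizeul, Klartag and Lehec (2026, Theorem 1.1) and Balasubramanian and Kasiviswanathan (2026). Only Theorems 3 and 4 use (4.1). With the earlier bound $c_*^2\le C\log p$ of Klartag (2023), they hold with an extra power of $\log p$ in the exponents.

Let $X^*$ be normal with the same mean and covariance as $X$, and independent of $(X,Y)$. Let $\mathrm{BL}(d)$ be the set of 1-Lipschitz functions from $\mathbb R^d$ to $[-1,1]$. We count arithmetic operations on real numbers, and charge polynomial cost for a singular value decomposition. Write
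$$
M(q,\varepsilon)=\exp\{(q/\varepsilon)^{Cq}\}\;p^{(q/\varepsilon)^C}.
$$
For fixed $q$, this is $p^{\mathrm{poly}(1/\varepsilon)}$.

**Theorem 1.** *Under (2.1), the procedure of Section 3 uses at most $M(q,\varepsilon)$ observations and operations. With probability at least $1-\varepsilon$, the following holds. For every $B\in\mathcal B$ there is $A\in\mathcal A$ such that $W=B-A$ has columns of length at most 2, and*
$$
\Big|E\Big[I\{Y\le y\}\big\{G(A^\top X,W^\top X)-G(A^\top X,W^\top X^*)\big\}\Big]\Big|\le\varepsilon \tag{4.2}
$$
*for all $y\in(-\infty,\infty]$ and $G\in\mathrm{BL}(2q)$. Moreover,*
$$
\big|E\{(\theta^\top X)^kG(W^\top X)\}-E\{(\theta^\top X^*)^kG(W^\top X^*)\}\big|\le\varepsilon \tag{4.3}
$$
*for $k=1,2$, all unit vectors $\theta$ and all $G\in\mathrm{BL}(q)$.*

By (4.2), the remainder $W^\top X$ behaves as independent normal noise. By (4.3), it satisfies the linearity and constant variance conditions against Lipschitz test functions, uniformly in $\theta$. Results of the Hall–Li type say that $A=0$ suffices for most $B$. Theorem 1 says that a short list of corrections suffices for every $B$.

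## 5. Composite quantile reduction without a model

For $L\ge1$, let $\mathrm{Lip}_L$ be the set of $L$-Lipschitz functions from $\mathbb R^q$ to $[0,1]$. Define
$$
\mathcal R(A)=\int\inf_{f\in\mathrm{Lip}_L}E\big[I\{Y\le y\}-f(A^\top X)\big]^2\,dP_Y(y). \tag{5.1}
$$
For a forecast distribution, this integrated squared error is the continuous ranked probability score on the rank scale. That score is proportional to the check loss integrated over all quantile levels [Gneiting and Ranjan (2011)]. So (5.1) is a rank version of the composite quantile minimum average variance criterion of Kong and Xia (2014).

Construct $\mathcal A$ with accuracy $c\varepsilon/L$. Take a finite set $\mathcal F\subset\mathrm{Lip}_L$ that approximates every member of $\mathrm{Lip}_L$ within $c\varepsilon$ on the centered ball of radius $C\sqrt{q/\varepsilon}$. The usual grid construction gives $\log|\mathcal F|\le(qL/\varepsilon)^{Cq}$.

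Put $J=\lceil C\varepsilon^{-2}\log(|\mathcal A||\mathcal F|/\varepsilon)\rceil$. Define $\hat{\mathcal R}(A)$ as in (5.1), but with $\mathcal F$ in place of $\mathrm{Lip}_L$, and with $P_Y$ and $E$ replaced by averages over two new samples of size $J$. Let $\hat A$ minimize $\hat{\mathcal R}$ over $\mathcal A$.

**Theorem 2.** *Under (2.1), $\hat A$ is computed with at most $M(q,\varepsilon/L)$ observations and operations. With probability at least $1-\varepsilon$,*
$$
\mathcal R(\hat A)\le\inf_{B\in\mathcal B}\mathcal R(B)+\varepsilon
\qquad\text{and}\qquad
|\hat{\mathcal R}(\hat A)-\mathcal R(\hat A)|\le\varepsilon .
$$

## 6. Estimation of the central subspace and the structural dimension

Now let (1.1) hold with an orthonormal $p\times q_0$ matrix $B_0$, where only a bound $q\ge q_0$ is known. Write $F(y\mid X)=m_y(B_0^\top X)$. We assume the following, with $0<\lambda\le1\le L$.

(A1) $X$ is isotropic and log-concave.

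(A2) $|\nabla m_y|\le L$ and $\|\nabla^2m_y\|\le L$ for all $y$.

(A3) $\displaystyle\int E\{\nabla m_y(B_0^\top X)\nabla m_y(B_0^\top X)^\top\}\,dP_Y(y)\succeq\lambda I_{q_0}$.

The matrix in (A3) is the distribution function analogue of the composite outer product of gradients of Kong and Xia (2014). Two derivatives suffice, whatever the value of $p$.

Given $0<\vartheta<1$, put $\varepsilon=c_1\lambda^3\vartheta^2/(q^2L^4)$, with $c_1$ a small absolute constant. For $d=0,\dots,q$, apply Section 5 to $X/c_*$, with $d$ columns and Lipschitz constant $c_*L$. This gives $\hat A_d$ and $\hat{\mathcal R}_d=\hat{\mathcal R}(\hat A_d)$; for $d=0$ only constants are fitted. Set
$$
\hat q=\min\{d:\hat{\mathcal R}_d\le\hat{\mathcal R}_q+5\varepsilon\},\qquad \hat{\mathcal S}=\operatorname{span}(\hat A_{\hat q}).
$$

**Theorem 3.** *Suppose that (A1)–(A3) hold. With probability at least $1-\vartheta$, we have $\hat q=q_0$ and $\|P_{\hat{\mathcal S}}-P_{\mathcal S_0}\|\le\vartheta$, where $P$ denotes orthogonal projection. The cost is at most $M(q,\varepsilon)$, so the exponent of $p$ is polynomial in $qL/(\lambda\vartheta)$.*

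*The conclusion still holds if we observe independent copies of $(X,Y')$, where $Y'$ is any response with $P(Y'\ne Y)\le\varepsilon/2$.*

The outliers may depend on $X$ in any way, and their tolerated proportion does not depend on $p$.

## 7. Examples

**Example 1 (Size of the list).** Let $X$ have independent coordinates with density $e^{-2|x|}$. This vector satisfies (2.1), and it shows that the exponent in Theorem 1 must grow polynomially, whatever method is used to build the list.

**Proposition 1.** *For this $X$, let $q=1$, $\varepsilon\le c$ and $p\ge\varepsilon^{-2}$. Suppose that for every $b\in\mathcal B$ a list $\mathcal A$ contains a vector $a$ such that $|b-a|\le2$ and (4.2) holds. Then $|\mathcal A|\ge p^{c/\varepsilon}$.*

**Example 2 (Halfspaces).** Let $Y\in\{0,1\}$. Let $\mathcal C_q$ be the class of Boolean functions of $q$ affine halfspaces, and put $\mathrm{opt}=\inf_{H\in\mathcal C_q}P\{H(X)\ne Y\}$.

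**Theorem 4.** *Let $X$ have any unknown log-concave density, and let the labels be arbitrary. With at most $M(q,\varepsilon)$ observations and operations, one can find $\hat H\in\mathcal C_q$ such that, with probability at least $1-\varepsilon$,*
$$
P\{\hat H(X)\ne Y\}\le\mathrm{opt}+\varepsilon .
$$
*In particular, halfspaces are properly and agnostically learnable in time $p^{\mathrm{poly}(1/\varepsilon)}$ under every log-concave density.*

Even for one halfspace and normal $X$, statistical query algorithms need complexity $p^{\Omega(1/\varepsilon^2)}$ [Diakonikolas, Kane, Pittas and Zarifis (2021)]. In that model of computation, the exponent in Theorem 4 is therefore optimal up to the degree of the polynomial.

## 8. Conclusions

Under a Poincaré inequality, every projection is a member of a computable list plus nearly independent normal noise. A search over all projections can therefore be replaced by a search over the list. For log-concave predictors, this gives exhaustive and outlier-resistant dimension reduction at the same type of cost, $p^{\mathrm{poly}(1/\varepsilon)}$, as for normal ones.

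The result is theoretical, and the procedure is not practical as it stands. Our proof gives an exponent of order $q^{37}\varepsilon^{-28}$ in Theorem 1, against the lower bound $c/\varepsilon$ of Proposition 1. The best power remains open. Theorem 3 concerns a prescribed accuracy and does not give a root-$n$ rate.

## Appendix: Proofs

In the proofs of Lemma A.1 and Theorem 1, the constants $C$ do not depend on $C_0$.

**Proof of Lemma 1.** We first show that, for every tensor $U$ of order $j$,
$$
E\langle U,H_j(X)\rangle^2\le(j!)^2\|U\|_F^2. \tag{A.1}
$$
Symmetrizing $U$ leaves the left side unchanged and does not increase the right side, so let $U$ be symmetric. The case $j=0$ is clear. For $j\ge1$, (2.2) gives $EH_j(X)=0$ and
$$
\partial_a\langle U,H_j(x)\rangle=j\langle U(e_a),H_{j-1}(x)\rangle .
$$
By (2.1) and induction, the left side of (A.1) is at most $j^2\{(j-1)!\}^2\sum_a\|U(e_a)\|_F^2$. This proves (A.1), and (i) follows by the Cauchy–Schwarz inequality.

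For (ii), let $D_{a,b}=E\{H_a(X)\otimes H_b(X)\}/(a!\,b!)$, viewed as a $p^a\times p^b$ matrix. By (A.1), $\|D_{a,b}\|\le1$. Computing $Ee^{(s+t)^\top X}/(Ee^{s^\top X}Ee^{t^\top X})$ from each expansion in (2.2) gives
$$
\sum_{a,b\ge1}\frac{\kappa_{a+b}(s^{\otimes a},t^{\otimes b})}{a!\,b!}
=\log\Big\{1+\sum_{a,b\ge1}D_{a,b}(s^{\otimes a},t^{\otimes b})\Big\}.
$$
Expand the logarithm. Then $\kappa_{a+b}/(a!\,b!)$ is a sum of terms
$$
\pm l^{-1}D_{a_1,b_1}\otimes\cdots\otimes D_{a_l,b_l},
$$
each symmetrized in its row indices and in its column indices. There is one term for each pair of compositions of $a$ and $b$ with a common length $l$, so there are at most $2^{a+b}$ terms. Symmetrization is an orthogonal projection, so each term has norm at most one. Since $a!\,b!\le r!$, (ii) follows. ∎

**Proof of Lemma 2.** We use the following inequality [Tropp (2012)]. For $d_1\times d_2$ matrices $Q_a$ and independent standard normal $\xi_a$,
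$$
P\Big(\Big\|\sum_a\xi_aQ_a\Big\|\ge s\Big)\le(d_1+d_2)e^{-s^2/(2\sigma^2)},\qquad
\sigma^2=\max\Big\{\Big\|\sum_aQ_aQ_a^\top\Big\|,\Big\|\sum_aQ_a^\top Q_a\Big\|\Big\}.
$$
Let $S'$ be a tensor with between one and $r$ free indices, and let $Q_a$ be a fixed unfolding of $S'(e_a)$. The two norms in $\sigma^2$ are the squared norms of two unfoldings of $S'$, in which the contracted index goes to the columns or to the rows. Hence $\sigma\le\|S'\|_*$. A union bound over the unfoldings gives, for $\xi\sim N(0,I_p)$ and $\tau=C\sqrt{r\log p}$,
$$
P\{\|S'(\xi)\|_*\le\tau\|S'\|_*\}\ge3/4. \tag{A.2}
$$

Put $t=2\tau/\beta$. We first study the procedure under the shifted law $g_j=tw_j+\xi_j$, with independent standard normal $\xi_j$. Choose unit vectors $x,z$ such that $x^\top S(w_1,\dots,w_r)z=\|S(w_1,\dots,w_r)\|$. Define
$$
n_j=\|S_j\|_*,\qquad \mu_j=x^\top S(g_1,\dots,g_j,w_{j+1},\dots,w_r)z .
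$$
Given $g_1,\dots,g_{j-1}$, the difference $\mu_j-t\mu_{j-1}$ is linear in $\xi_j$, so it is nonnegative with probability at least $1/2$. Together with (A.2), this shows that with probability at least $4^{-r}$,
$$
\mu_j\ge t\mu_{j-1}\quad\text{and}\quad\|S_{j-1}(\xi_j)\|_*\le\tau n_{j-1}\qquad\text{for all }j.
$$
On this event, $n_j\ge\mu_j>0$ for all $j$, and
$$
n_r\ge t^r\mu_0\ge(t\beta)^rn_0 .
$$
Hence some $j$ has $n_j\ge t\beta n_{j-1}$. For this $j$, (2.3) gives $|u_j|\le n_{j-1}$ and
$$
t\,u_j^\top w_j=n_j-u_j^\top\xi_j\ge(t\beta-\tau)n_{j-1}=\tfrac12t\beta n_{j-1}.
$$
Therefore $v_j^\top w_j\ge\beta/2$.

The likelihood ratio of the shifted law to the standard one has second moment at most $e^{rt^2}$ under the standard law. By the Cauchy–Schwarz inequality, the desired event has standard probability at least $16^{-r}e^{-rt^2}\ge p^{-Cr^2/\beta^2}$. ∎

**Lemma A.1.** *A regular pair $(A,W)$ satisfies (4.2) and (4.3) with $\varepsilon/2$ in place of $\varepsilon$.*

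**Proof.** *Step 1: trigonometric test functions.* Compose $G$, in each coordinate, with the $4R$-periodic triangular wave that equals the identity on $[-R,R]$. Then convolve each coordinate with the density proportional to $\{\sin(Rx/4)/x\}^4$. This density has variance at most $C/R^2$, and its characteristic function vanishes outside $[-R,R]$.

The result is a real trigonometric polynomial bounded by one, with frequencies in $\Omega\times\Omega$ for (4.2) and in $\Omega$ for (4.3). It is within $C\sqrt q/R$ of $G$ on the cube with sides $[-R,R]$. The arguments of $G$ have second moments at most $10q$, and $\theta^\top X$ and $\theta^\top X^*$ have bounded fourth moments. The replacement therefore changes each expectation by at most $C\sqrt q/R=C\varepsilon/C_0$. From now on, $G$ denotes such a polynomial.

*Step 2: bounds on the cumulant polynomial.* Let $\Lambda$ be the Taylor polynomial of degree $K+2$ of $\log Ee^{t^\top X}$. Write $\Lambda=\Lambda_0+\Lambda_1$, where $\Lambda_0(t)=t^\top EX+t^\top\Sigma t/2$.

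For a polynomial $Q$ on $\mathbb R^p$, expand $Q(Wx)=\sum_\gamma Q_\gamma x^\gamma$ and put $[Q]=\sum_\gamma|Q_\gamma|(2R)^{|\gamma|}$. This quantity is submultiplicative. It bounds $|Q(tW\omega)|$ for complex $|t|\le2$ and $\omega\in\Omega$. It also bounds the norm of the differential operator $Q(W\nabla)$ on trigonometric polynomials with frequencies in $\Omega$, equipped with the supremum norm. The last fact follows from Bernstein's inequality $\|\partial_ih\|_\infty\le R\|h\|_\infty$.

By (3.1), $[\Lambda_1]\le\sum_{r\ge3}\delta^{r-2}(2\rho)^r$, and similar sums bound the directional derivatives. Thus, for unit $\theta$,
$$
[\Lambda_1]\le C\delta\rho^3,\quad[\partial_\theta\Lambda_1]\le C\delta\rho^2,\quad[\partial_\theta^2\Lambda_1]\le C\delta\rho,\quad[\partial_\theta\Lambda_0]\le3\rho,\quad[\partial_\theta^2\Lambda_0]\le1. \tag{A.3}
$$
In particular, the operator $\mathcal E=\exp\{\Lambda_1(W\nabla)\}$ satisfies $\|\mathcal E-I\|\le C\delta\rho^3\le1$.

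*Step 3: a single frequency.* Fix $\omega\in\Omega$ and put $w=W\omega$. Then $|w|\le\sum_i|\omega_i|\le\rho$. We consider two kinds of weight $\chi$, each with an associated entire function $F$:
$$
\chi=(\theta^\top X)^k,\quad k=0,1,2,\qquad F(t)=(\partial_\theta^ke^\Lambda)(tw);
$$
$$
\chi=I\{Y\le y\}h(A^\top X),\qquad F(t)=e^{\Lambda(tw)}\sum_{j=0}^K\frac{t^j}{j!}T_j(\chi)(w^{\otimes j}).
$$
In the second line, $h$ is complex, with $|h|\le1$ and with real and imaginary parts in $\mathcal H$.

By (2.2), for $r\le K$ the coefficient of $t^r$ in $F$ is $E\{\chi(w^\top X)^r\}/r!$. By (A.3) and (3.2), $|F(t)|\le e^{C\rho^2}$ on $|t|=2$. Cauchy's estimate then bounds the $r$th coefficient by $2^{-r}e^{C\rho^2}$, for every $r$.

Expand $e^{iw^\top X}$ to order $K-1$. Since $K$ is even and $|\chi|\le1+(\theta^\top X)^2$, the remainder contributes at most
$$
E\big[\{1+(\theta^\top X)^2\}(w^\top X)^K\big]/K!
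$$
to $E(\chi e^{iw^\top X})$. This is the sum of the $K$th coefficients in the cases $k=0$ and $k=2$. Hence
$$
|E(\chi e^{iw^\top X})-F(i)|\le2^{-K}e^{C\rho^2}. \tag{A.4}
$$
We have $\log N\le2\rho$, $\log(1/\varepsilon)\le\rho$ and $K\ge2C_0\rho^2$. So $N$ times the bound in (A.4) is at most $\varepsilon/8$.

*Step 4: proof of (4.2).* Write $G(u,z)=\sum_{\omega\in\Omega}c_\omega(u)e^{i\omega^\top z}$. Each $c_\omega$ is an admissible $h$ in Step 3. Let
$$
\bar G(u,z)=EG(u,z+W^\top X^*)=e^{\Lambda_0(W\nabla)}G(u,z),
$$
where all derivatives act on $z$. Summing (A.4) over $\omega$ shows that $E[I\{Y\le y\}G(A^\top X,W^\top X)]$ is within $\varepsilon/8$ of
$$
\sum_{j=0}^K\frac1{j!}\sum_{\alpha\in\{1,\dots,q\}^j}T_j(\psi_\alpha)(w_{\alpha_1},\dots,w_{\alpha_j}),
$$
where
$$
\psi_\alpha=I\{Y\le y\}\,(\partial_{\alpha_1}\cdots\partial_{\alpha_j}\mathcal E\bar G)(A^\top X,0).
$$
By Bernstein's inequality, the function $(\partial_{\alpha_1}\cdots\partial_{\alpha_j}\mathcal E\bar G)(\cdot,0)/(2R^j)$ belongs to $\mathcal H$. So (3.2) bounds the terms with $j\ge1$ by $2\sum_{j\ge1}(\rho\delta)^j\le4\rho\delta$ in total.

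The term with $j=0$ is within $C\delta\rho^3$ of
$$
E[I\{Y\le y\}\bar G(A^\top X,0)]=E[I\{Y\le y\}G(A^\top X,W^\top X^*)].
$$

*Step 5: proof of (4.3).* The Fourier coefficients of $G$ are bounded by one. Summing (A.4) again shows that $E\{(\theta^\top X)^kG(W^\top X)\}$ is within $\varepsilon/8$ of $\{\mathcal E\,Q_k(W\nabla)\bar G\}(0)$. Here $\bar G(z)=EG(z+W^\top X^*)$ and
$$
Q_1=\partial_\theta\Lambda,\qquad Q_2=\partial_\theta^2\Lambda+(\partial_\theta\Lambda)^2 .
$$
Setting $\Lambda_1=0$ in this expression gives exactly $E\{(\theta^\top X^*)^kG(W^\top X^*)\}$. By (A.3), doing so changes it by at most $C\delta\rho^5=C\varepsilon/C_0$.

For large $C_0$, the errors in each of (4.2) and (4.3) add up to at most $\varepsilon/2$. ∎

**Proof of Theorem 1.** Fix $B\in\mathcal B$. Suppose that a run has reached a matrix $A$ such that $W=B-A$ lies in $\mathcal B$ but $(A,W)$ is not regular. We claim that, conditionally on the past and with probability at least $\nu$, the next iteration reduces the squared length of one column of $W$ by at least $\eta^2$.

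*Estimation.* Each entry of $\kappa_r$ or $T_j(\psi)$ is a sum, over set partitions, of products of mixed moments. Let $|\psi|\le2$. There are at most $2(p+1)^{K+2}$ such moments, and the variables averaged in them have $L^2$ norm at most $K^{CK}$. The number of partitions, their coefficients and the products of moments are also at most $K^{CK}$. By Chebyshev's inequality and the choice of $m$, Step 2 therefore gives $\|\hat S-S\|_F\le\zeta$ with probability at least $1/2$.

*Violation of (3.1).* Suppose that (3.1) fails at order $r$. Step 1 selects $S=\kappa_r$ with probability $1/(2K)$. On the estimation event, Lemma 1(ii) gives
$$
\|\hat S(w_{\alpha_1},\dots,w_{\alpha_{r-2}})\|\ge\tfrac12r!\,\delta^{r-2},\qquad\|\hat S\|_*\le2^{r+1}r!.
$$
The ratio of these two quantities is at least $(\delta/32)^{r-2}$.

*Violation of (3.2).* Suppose that (3.2) fails at order $j$ for $\psi=I\{Y\le y\}h(A^\top X)$. Lemma 1(i) forces $P(Y\le y)\ge\|\psi\|_2^2\ge\zeta^2$. By the quantile transform, the random threshold $y'$ in Step 1 satisfies
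$$
y'\le y\quad\text{and}\quad P(y'<Y\le y)\le\zeta^2/4
$$
with probability at least $\zeta^2/4$.

The real coefficients of $h$ lie in $[-2,2]$. So the random polynomial $h'$ in Step 1 is uniformly within $\zeta/2$ of $h$ with probability at least $\{\zeta/(8N)\}^N$. On these two events, $\psi'=I\{Y\le y'\}h'(A^\top X)$ satisfies $|\psi'|\le2$ and $\|\psi'-\psi\|_2\le\zeta$.

If, in addition, the coin shows tails, the order $j$ is drawn and the estimation event occurs, then Lemma 1(i) gives
$$
|\hat S(w_{\alpha_1},\dots,w_{\alpha_j})|\ge\tfrac12j!\,\delta^j,\qquad\|\hat S\|_*\le\|\hat S\|_F\le2\,j!.
$$
The ratio is at least $(\delta/32)^j$.

*Progress.* In both cases Lemma 2 applies with $\beta=\delta/32=2\eta$. With probability at least $p^{-CK^2/\delta^2}$, some output $v$ and some column $w$ of $W$ satisfy $v^\top w\ge\eta$. Step 3 selects this pair with probability at least $1/(Kq)$, and then
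$$
|w-\eta v|^2\le|w|^2-\eta^2 .
$$
The product of all the probabilities above is at least $\nu$, which proves the claim.

Initially $\|W\|_F^2\le q$. Successful iterations keep $W$ in $\mathcal B$, and hence keep the columns of $A$ of length at most 2. There can be at most $q/\eta^2$ of them in a row. So each run visits a regular pair $(A,B-A)$ with probability at least $\nu^T$.

*Uniformity in $B$.* Take an $(\varepsilon/C_0)$-net of $\mathcal B$ in Frobenius norm, with at most $(3C_0\sqrt q/\varepsilon)^{pq}$ points. By the choice of the number of runs and a union bound, with probability at least $1-\varepsilon$ every point of the net has a regular pair with $A\in\mathcal A$.

For a general $B$, use the matrix $A$ of the nearest net point. The columns of $B-A$ then have length at most 2. Since $G$ is Lipschitz, the expectations in (4.2) and (4.3) change by at most $C\varepsilon/C_0$. Lemma A.1 now gives both inequalities.

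*Cost.* One iteration costs at most $N^C\zeta^{-C}(pK)^{CC_0K}$. Also,
$$
T\log(1/\nu)=C_0TN\log(N/\zeta)+C_0TK^2\delta^{-2}\log p .
$$
The quantities $T$, $K$, $1/\delta$ and $\log(1/\zeta)$ are bounded by fixed powers of $q/\varepsilon$, and $N$ is bounded by a fixed power of $(q/\varepsilon)^q$. This gives the bound $M(q,\varepsilon)$. ∎

**Proof of Theorem 2.** Given $B\in\mathcal B$, take $A$ from Theorem 1 at accuracy $c\varepsilon/L$. For $f\in\mathrm{Lip}_L$,
$$
[I\{Y\le y\}-f]^2=I\{Y\le y\}(1-2f)+f^2 .
$$
Apply (4.2) to multiples of $1-2f(u+z)$ and $f^2(u+z)$, using the threshold $\infty$ for the latter. Then apply Jensen's inequality. With $\bar f(u)=Ef(u+W^\top X^*)$, we obtain
$$
\begin{aligned}
E[I\{Y\le y\}-f(B^\top X)]^2
&\ge E[I\{Y\le y\}-f(A^\top X+W^\top X^*)]^2-\varepsilon/2\\
&\ge E[I\{Y\le y\}-\bar f(A^\top X)]^2-\varepsilon/2 .
\end{aligned}
$$
Since $\bar f\in\mathrm{Lip}_L$ and $A$ does not depend on $y$ or $f$, it follows that $\mathcal R(A)\le\mathcal R(B)+\varepsilon/2$.

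Every $A\in\mathcal A$ has $E|A^\top X|^2\le8q$. Hence replacing $\mathrm{Lip}_L$ by $\mathcal F$ changes $\mathcal R(A)$ by at most $\varepsilon/8$. Apply Hoeffding's inequality to the two samples, with a union bound over $\mathcal A$, $\mathcal F$ and the sampled thresholds. With probability at least $1-\varepsilon/2$, this gives $|\hat{\mathcal R}-\mathcal R|\le\varepsilon/4$ on $\mathcal A$. Both assertions follow. ∎

**Lemma A.2.** *Assume (A1)–(A3). Let $A$ have at most $q$ columns, with span $V$, and let $\Delta=\|(I-P_V)B_0\|$. Then, for any bounded functions $f_y$,*
$$
\int E\{m_y(B_0^\top X)-f_y(A^\top X)\}^2\,dP_Y(y)\ge\frac{c\lambda^3}{q^2L^4}\,\Delta^2 .
$$

**Proof.** Let $\Delta>0$. Choose a unit vector $b\in\mathcal S_0$ with $|(I-P_V)b|=\Delta$. Put $v=(I-P_V)b/\Delta$ and $a=B_0^\top v$. Then $v\perp V$ and $\Delta\le|a|\le1$.

The projection of $X$ on $V+\mathcal S_0$ has an isotropic log-concave density $\varphi$ in dimension $d\le2q$. Such a density satisfies $\varphi(u)\ge e^{-Cd}\sup\varphi$ for $|u|\le1/9$ [Lovász and Vempala (2007), Theorem 5.14]. For $s=9t\le1/2$ and $u\in\{0,v/9\}$, log-concavity then gives
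$$
\varphi\{(1-s)x+su\}\ge e^{-Cds}\varphi(x).
$$
A change of variables yields
$$
\int\min\{\varphi(x),\varphi(x+tv)\}\,dx\ge(1-s)^de^{-Cds}\ge1-Cqt. \tag{A.5}
$$

Let $e_y(x)=m_y(B_0^\top x)-f_y(A^\top x)$. Since $A^\top v=0$,
$$
D_y(x):=e_y(x+tv)-e_y(x)=m_y(B_0^\top x+ta)-m_y(B_0^\top x).
$$
By (A2),
$$
|D_y|\le Lt|a|,\qquad D_y^2\ge\tfrac12t^2(a^\top\nabla m_y)^2-\tfrac14L^2t^4|a|^2 .
$$
The integral of $D_y^2$ against the minimum in (A.5) is at most $4Ee_y^2(X)$. Hence
$$
ED_y^2(X)\le4Ee_y^2(X)+CqL^2t^3|a|^2 .
$$
Integrating over $y$ and using (A3),
$$
4\int Ee_y^2(X)\,dP_Y(y)\ge t^2|a|^2\big(\tfrac12\lambda-\tfrac14L^2t^2-CqL^2t\big).
$$
Take $t=c\lambda/(qL^2)$. ∎

**Proof of Theorem 3.** By (4.1), $X/c_*$ satisfies (2.1). Let $\mathcal R$ be the criterion for the uncontaminated response, and put
$$
\mathcal R_0=\int E[I\{Y\le y\}-F(y\mid X)]^2\,dP_Y(y).
$$
Then $\mathcal R(A)\ge\mathcal R_0$ for every $A$. Equality is attained in $\mathcal B$ when there are at least $q_0$ columns. Replacing $Y$ by $Y'$ changes the criterion by at most $2P(Y'\ne Y)\le\varepsilon$, because the inner expectation and the outer integral each change by at most $P(Y'\ne Y)$.

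With probability at least $1-(q+1)\varepsilon\ge1-\vartheta$, the conclusions of Theorem 2 hold for all $d$. On this event,
$$
\mathcal R_0-2\varepsilon\le\hat{\mathcal R}_d\le\mathcal R_0+3\varepsilon\qquad\text{for }d\ge q_0 .
$$
Therefore $\hat q\le q_0$, and
$$
\mathcal R(\hat A_{\hat q})\le\hat{\mathcal R}_{\hat q}+2\varepsilon\le\hat{\mathcal R}_q+7\varepsilon\le\mathcal R_0+10\varepsilon .
$$
For small $c_1$, Lemma A.2 now gives $\|(I-P_{\hat{\mathcal S}})B_0\|\le\vartheta<1$. This forces $\dim\hat{\mathcal S}\ge q_0$, so $\hat q=\dim\hat{\mathcal S}=q_0$. For subspaces of equal dimension, $\|(I-P_{\hat{\mathcal S}})B_0\|=\|P_{\hat{\mathcal S}}-P_{\mathcal S_0}\|$. ∎

**Proof of Proposition 1.** Let $|w|\le2$ and $x_i=w_i^2/4\le1$. Then
$$
E\cos(w^\top X)-E\cos(w^\top X^*)=\prod_i(1+x_i)^{-1}-e^{-\sum_ix_i}\ge e^{-1}\sum_i\{x_i-\log(1+x_i)\}\ge c\sum_iw_i^4 .
$$
So (4.2), with $y=\infty$ and $G(u,z)=\cos z$, implies $\sum_i(b_i-a_i)^4\le C\varepsilon$.

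For a set $S$ of $k$ coordinates, let $b_S=k^{-1/2}\sum_{i\in S}e_i$. If $|S\cap S'|\le k/2$, then the fourth powers of the coordinates of $b_S-b_{S'}$ sum to at least $1/k$. With $k=\lfloor c/\varepsilon\rfloor$, no single $a$ can serve both vectors.

A fraction at most $2^k(k/p)^{k/2}$ of all $k$-sets meets a given $k$-set in more than $k/2$ points. A greedy choice therefore gives at least $\{p/(4k)\}^{k/2}\ge p^{k/4}$ sets whose pairwise intersections have size at most $k/2$. Each needs its own member of $\mathcal A$. ∎

**Proof of Theorem 4.** Standardized log-concave marginals have bounded fourth moments. By Chebyshev's inequality, $(p/\varepsilon)^C$ observations therefore give an affine change of variables after which, with probability at least $1-\varepsilon$,
$$
|EX|\le1,\qquad cI\preceq\Sigma\preceq c_*^{-2}I .
$$
Then (2.1) holds by (4.1). Every unit projection of $X$ has a log-concave density with variance at least $c$, so this density is bounded by $C$. The class $\mathcal C_q$ is invariant under the change of variables.

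Take a classifier with error at most $\mathrm{opt}+\varepsilon$. Write it as $H(B^\top X)$, where $B$ has unit columns and $H(z)\in\{0,1\}$ is a function of the indicators $I\{z_i\le t_i\}$. Let $U$ be uniform on $[-\varepsilon/q,\varepsilon/q]^q$, independent of everything else, and put $G(z)=EH(z+U)$. Then
$$
E|G(B^\top X)-H(B^\top X)|\le C\varepsilon,
$$
and $G$ is Lipschitz with constant at most $q^{3/2}/\varepsilon$.

The error of a randomized classifier that predicts 1 with probability $G$ is
$$
P(Y=1)+E\big[(2I\{Y\le0\}-1)\,G\big].
$$
Apply Theorem 1 with accuracy $\varepsilon^2/q^{3/2}$. By (4.2), some $A\in\mathcal A$ satisfies
$$
P\{H(A^\top X+W^\top X^*+U)\ne Y\}\le\mathrm{opt}+C\varepsilon .
$$
The vector $W^\top X^*+U$ is independent of $(X,Y)$. So some fixed $z$ gives the same bound for $x\mapsto H(A^\top x+z)$, which belongs to $\mathcal C_q$.

It remains to minimize the empirical error over $A\in\mathcal A$, all thresholds and all Boolean functions, on a new sample of size $n$. These classifiers produce at most $|\mathcal A|(n+1)^q2^{2^q}$ labelings. By the Vapnik–Chervonenkis inequality, a sample size polynomial in $2^q$, $1/\varepsilon$ and $\log|\mathcal A|$ gives excess error at most $\varepsilon$, with probability at least $1-\varepsilon$. Enumerating the labelings stays within the stated cost. Replacing $\varepsilon$ by $\varepsilon/C$ completes the proof. ∎

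## References

Balasubramanian, K. and Kasiviswanathan, S. (2026). A dimension-free bound on the Poincaré constant of isotropic log-concave measures. arXiv:2610.07728.

Bizeul, P., Klartag, B. and Lehec, J. (2026). Presenting a proof of the Kannan–Lovász–Simonovits conjecture. arXiv:2610.05474.

Blais, E., O'Donnell, R. and Wimmer, K. (2010). Polynomial regression under arbitrary product distributions. *Mach. Learn.* **80**.

Cook, R. D. (1998). *Regression Graphics*. Wiley.

Dalalyan, A., Juditsky, A. and Spokoiny, V. (2008). A new algorithm for estimating the effective dimension-reduction subspace. *J. Mach. Learn. Res.* **9**.

Damian, A., Lee, J. D. and Bruna, J. (2025). The generative leap: Sharp sample complexity for efficiently learning Gaussian multi-index models. arXiv:2506.05500.

Diaconis, P. and Freedman, D. (1984). Asymptotics of graphical projection pursuit. *Ann. Statist.* **12**.

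Diakonikolas, I., Iakovidis, G., Kane, D. M. and Zarifis, N. (2025). Robust learning of multi-index models via iterative subspace approximation. arXiv:2502.09525.

Diakonikolas, I., Kane, D. M., Kontonis, V., Tzamos, C. and Zarifis, N. (2021). Agnostic proper learning of halfspaces under Gaussian marginals. *COLT*.

Diakonikolas, I., Kane, D. M. and Ma, M. (2026). Robust learning of multi-index models under logconcave distributions via weak partial learners. arXiv:2610.41961.

Diakonikolas, I., Kane, D. M., Pittas, T. and Zarifis, N. (2021). The optimality of polynomial regression for agnostic learning under Gaussian marginals in the SQ model. *COLT*.

Freud, G., Giroux, A. and Rahman, Q. I. (1978). Sur l'approximation polynomiale avec poids $\exp(-|x|)$. *Canad. J. Math.* **30**.

Frieze, A. and Kannan, R. (1999). Quick approximation to matrices and applications. *Combinatorica* **19**.

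Gneiting, T. and Ranjan, R. (2011). Comparing density forecasts using threshold- and quantile-weighted scoring rules. *J. Bus. Econom. Statist.* **29**.

Gromov, M. and Milman, V. D. (1983). A topological application of the isoperimetric inequality. *Amer. J. Math.* **105**.

Hall, P. and Li, K.-C. (1993). On almost linearity of low dimensional projections from high dimensional data. *Ann. Statist.* **21**.

Kalai, A. T., Klivans, A. R., Mansour, Y. and Servedio, R. A. (2008). Agnostically learning halfspaces. *SIAM J. Comput.* **37**.

Kane, D. M., Klivans, A. and Meka, R. (2013). Learning halfspaces under log-concave densities: Polynomial approximations and moment matching. *COLT*.

Klartag, B. (2007). A central limit theorem for convex sets. *Invent. Math.* **168**.

Klartag, B. (2023). Logarithmic bounds for isoperimetry and slices of convex sets. *Ars Inven. Anal.*

Kong, E. and Xia, Y. (2014). An adaptive composite quantile approach to dimension reduction. *Ann. Statist.* **42** 1657–1688.

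Ledoux, M. and Talagrand, M. (1991). *Probability in Banach Spaces*. Springer.

Li, K.-C. (1991). Sliced inverse regression for dimension reduction. *J. Amer. Statist. Assoc.* **86**.

Liu, A. and Li, J. (2022). Clustering mixtures with almost optimal separation in polynomial time. *STOC*.

Lovász, L. and Vempala, S. (2007). The geometry of logconcave functions and sampling algorithms. *Random Structures Algorithms* **30**.

Ma, T., Shi, J. and Steurer, D. (2016). Polynomial-time tensor decompositions with sum-of-squares. *FOCS*.

Servedio, R. A. (2007). Every linear threshold function has a low-weight approximator. *Comput. Complexity* **16**.

Steinberger, L. and Leeb, H. (2018). On conditional moments of high-dimensional random vectors given lower-dimensional projections. *Bernoulli* **24**.

Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* **12**.

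Xia, Y. (2007). A constructive approach to the estimation of dimension reduction directions. *Ann. Statist.* **35**.

Xia, Y., Tong, H., Li, W. K. and Zhu, L.-X. (2002). An adaptive estimation of dimension reduction space. *J. R. Stat. Soc. Ser. B* **64**.
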